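\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Coro}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[On algebraicity of superintegrable systems]{On algebraicity of maximally superintegrable systems in arbitrary dimension}
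\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth connected Riemannian manifold of dimension $n$ with a smooth potential. The corresponding Hamiltonian system is \emph{maximally superintegrable} if it has $2n-1$ independent first integrals polynomial in momenta. Matveev conjectured that a surface with maximally superintegrable geodesic flow is real-analytic. We answer this question in every dimension, with potentials, and in a stronger form: near every point there are coordinates in which the metric, the potential and all polynomial integrals are analytic and algebraic. In particular, every maximally superintegrable potential on a domain of $\R^n$ is an algebraic function of the Cartesian coordinates. Nothing is assumed about the degrees of the integrals or about separation of variables. The main difficulty arises for $n\geq3$, where the statement is false in Lorentzian signature.
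\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kepler problem and the isotropic oscillator have so many conserved quantities that their trajectories are found by solving algebraic equations in the momenta. The search for other systems with this property goes back to Darboux and Koenigs, and is surveyed in \cite{MPW}. This paper concerns a question that precedes any classification: which functions can occur in such a system?

Let $M$ be a connected $C^\infty$ manifold of dimension $n\geq 2$, with a $C^\infty$ Riemannian metric $g$ and a $C^\infty$ real function $V$. A \emph{polynomial integral} is a smooth function on $T^*M$, polynomial of bounded degree on the fibers, which Poisson commutes with
$h=\frac12|p|^2+V$. For $V=0$ the flow of $h$ is the geodesic flow.

\begin{Def}
The system $(M,g,V)$ is \emph{maximally superintegrable} if it has $2n-1$ polynomial integrals whose differentials are linearly independent at some point.
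\end{Def}

\begin{Def}
A function $b$ on a domain of $\R^n$ is \emph{Nash} if it is real-analytic and $Q(x,b(x))=0$ for some nonzero polynomial $Q$.
\end{Def}

The existing structure theory restricts either the degrees of the integrals or the dimension. Systems with quadratic integrals are studied in \cite{Koenigs,KKM} and, in arbitrary dimension, in \cite{KSV}. Surfaces with one linear and one cubic integral are described in \cite{MS,VDS}, and separable planar potentials with an integral of degree three or four in \cite{Gravel,MSW}.

For arbitrary degrees, the closest work is that of Matveev \cite{Matveev}. He proved that, for a superintegrable surface, the Poisson bracket of two integrals is an algebraic function of the integrals and the Hamiltonian. He conjectured that the metric itself is real-analytic, and proved a special case of this conjecture. For $n\geq3$ we know of no published regularity result valid for all degrees. Our main theorem covers all dimensions.

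\begin{Theorem}\label{th:main}
Let $(M,g,V)$ be maximally superintegrable. Then every point of $M$ has a coordinate neighborhood in which the coefficients of $g$, the function $V$, and the coefficients of every polynomial integral are Nash functions.
\end{Theorem}

Isometries between analytic Riemannian metrics are analytic, so these charts are analytically compatible.

\begin{Coro}\label{co:analytic}
A maximally superintegrable system is real-analytic with respect to an analytic atlas compatible with the smooth structure of $M$.
\end{Coro}

In Euclidean space no change of coordinates is needed.

\begin{Theorem}\label{th:euclid}
If $M$ is a domain of Euclidean space $\R^n$ and $(M,g,V)$ is maximally superintegrable, then $V$ is a Nash function of the Cartesian coordinates.
\end{Theorem}

The number of integrals cannot be lowered: every smooth radial potential on $\R^n$ has $2n-2$ independent polynomial integrals. The quantum analogue of Theorem~\ref{th:euclid} is false, since Painlev\'e transcendents occur as superintegrable quantum potentials \cite{Gravel}. Finally, positivity of $g$ is essential for $n\geq 3$, as the following known example shows (see \cite{KT}).

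\begin{rk}\label{rk:wave}
Let $a$ be any smooth function and consider the Lorentzian plane wave
$h=p_up_v+\frac12|p_y|^2+\frac12a(u)|y|^2p_v^2$, where $y\in\R^{n-2}$. The functions
\[
h,\qquad p_v,\qquad f(u)p_{y_i}-f'(u)y_ip_v,\qquad p_v(2vp_v+y\cdot p_y)-2uh,
\]
where $f$ runs over a basis of solutions of $f''+af=0$, are $2n-1$ independent integrals. If $a$ vanishes on an interval but not identically, then the metric is not analytic in any atlas.
\end{rk}

Let us describe the proof. Its plan has parallels in the work of Jean, Maslovskaya and Zelenko \cite{JMZ} on projectively equivalent sub-Riemannian metrics. They recover the map matching two extremal flows from a linear algebraic system, whose solution is rational on the fibers up to a square root. They obtain geometric information first from the divisibility properties of this solution, and then from the terms of extreme weighted degree.

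Here there is only one flow. We produce a second, infinitely near one by applying an abstract derivation to the coefficients of the integrals. The infinitesimal map matching the two flows solves a linear system and is rational in momenta (Section~\ref{se:system}). If it has no poles, then it comes from a vector field on $M$. This bounds the transcendence degree of the coefficients.

In Section~\ref{se:div} we show that a pole can only come from a complex foliation of $M$ by totally geodesic null hypersurfaces. Such poles are responsible for Remark~\ref{rk:wave}. The foliations also exist on many Riemannian manifolds, where they correspond to conformal foliations of codimension two with totally geodesic leaves \cite{BW}. To exclude the poles we play each foliation against its complex conjugate. Section~\ref{se:pairs} shows that distinct poles do not interact. In Section~\ref{se:nopoles} a weighted approximation reduces the leading coefficient of a pole to a single monomial, and this leads to a contradiction. Surfaces need only a small part of this argument.

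All of this is done with Taylor series at an arbitrary point. We return to smooth functions in Section~\ref{se:smooth}. Two technical statements are proved in the appendices.

\section{Preliminaries}

\subsection{Homogeneous integrals}
From now on $(M,g,V)$ is maximally superintegrable. The even and odd parts of an integral are integrals. We may therefore fix integrals $F_1,\dots,F_{2n-1}$, independent at some point, each of which is even or odd in $p$.

Introduce a parameter $\eps$ of degree $2$, the momenta having degree $1$. After multiplying their homogeneous components by powers of $\eps$, the $F_a$ become homogeneous in $(\eps,p)$ and commute with
\[
H=\tfrac12|p|^2+\eps V .
\]
We write $\{F,G\}=\sum_i(\partial_{p_i}F\,\partial_iG-\partial_iF\,\partial_{p_i}G)$, $X_F=\{F,\cdot\}$ and $X=X_H$. The projection of $X$ to $M$ is the vector $p^\sharp$ with components $p^i=\sum_j g^{ij}p_j$. Let $\mathrm{vol}$ be the Liouville volume.

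\begin{Lemma}\label{le:j}
There is a homogeneous polynomial integral $j$ of $H$ such that
\begin{equation}\label{eq:j}
dF_1\wedge\dots\wedge dF_{2n-1}=j\,\iota_X\mathrm{vol}\mod d\eps .
\end{equation}
The Taylor series of $j$ at every point of $M$ is nonzero.
\end{Lemma}

\begin{proof}
Write the left-hand side as $\iota_Z\mathrm{vol}$. The field $Z$ is polynomial in $(\eps,p)$ and collinear with $X$. Its projection satisfies $Z^ip^l=Z^lp^i$, so $Z=jX$ with $j$ polynomial and nonzero. Both $Z$ and $X$ are divergence free, so $Xj=0$. The part of $j$ of highest degree in $p$ is a nonzero Killing tensor. A Killing tensor on a connected manifold is determined by a finite jet at any point \cite{Wolf,KM}, which gives the last claim.
\end{proof}

\subsection{The field of Taylor series}
Until Section~\ref{se:smooth} we fix a point of $M$, choose coordinates $x$ centered there, and replace all coefficients by their Taylor series. Let $k_0$ be a real closure of the fraction field of $\R[[x]]$, and set $k=k_0(\sqrt{-1})$. The field $k$ is algebraically closed. The derivations $\partial_i$ extend to $k$ and commute with complex conjugation, and their common kernel is $\C$.

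Vectors, covectors and tensors have coefficients in $k$, and $g$ is extended bilinearly. Since $g$ has an orthonormal frame over $k_0$,
\begin{equation}\label{eq:pos}
g(\theta,\bar\theta)>0\qquad\text{for every }\theta\neq0 .
\end{equation}

Set $L=k(\eps,p)$. A derivation $Z$ of $L$ is \emph{geometric} if it is an $L$-linear combination of the $\partial_i$, $\partial_{p_i}$ and $\partial_\eps$. Its \emph{projection} is the vector $(Zx^1,\dots,Zx^n)$, and it is \emph{vertical} if this vector is zero. For $G\in L$, we denote by $dG$ the linear form $Z\mapsto ZG$ on geometric derivations. The \emph{rank} of a set of functions is the dimension of the span of their differentials.

The rational integrals form a field
\[
K=\{G\in L: XG=0\},
\]
which is closed under the Poisson bracket. It contains $\eps$ and the $F_a$, so it has rank $2n$ by Lemma~\ref{le:j}.

\subsection{Algebraic and functional independence}
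Let $\F$ be a finite extension of a field $k(\pi_1,\dots,\pi_l)$ of rational functions. Let $\cT$ be the $\F$-span of the commuting derivations $\partial_1,\dots,\partial_n,\partial_{\pi_1},\dots,\partial_{\pi_l}$ of $\F$. Choose a subset $\cN\subset\cT$ and some of the $\partial_{\pi_i}$. Denote by $\cL$ the smallest $\F$-subspace of $\cT$ which contains them and is closed under brackets, and by $C'\subset \F$ the common kernel of $\cL$.

\begin{Prop}\label{pr:zero}
If $G_1,\dots,G_m\in\F$ are killed by $\cN$ and algebraically independent over $C'$, then the restrictions of $dG_1,\dots,dG_m$ to $\cL$ are linearly independent.
\end{Prop}

The proof is in Appendix~\ref{ap:zero}. Except in Lemma~\ref{le:quotient}, we choose all the $\partial_{\pi_i}$, and we write $\cL=\cL(\cN)$. The projection of $\cL(\cN)$ is then stable under the $\partial_{\pi_i}$, so its reduced echelon basis has entries in $k$. Hence $\cL(\cN)$ is the preimage of $\cC\otimes\F$ for some subspace $\cC=\cC(\cN)\subset k^n$ closed under brackets, and $C'$ is the kernel of $\cC$ in $k$.

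For $\F=L$ and $\cN=\{X\}$ we have $\cC=k^n$. This gives the following statement, which for polynomial integrals on surfaces goes back to \cite{Matveev}.

\begin{Coro}\label{co:K}
The rank of a subset of $K$ equals its transcendence degree over $\C$. In particular, $K$ is algebraic over $\C(\eps,F_1,\dots,F_{2n-1})$.
\end{Coro}

\subsection{Leading terms}
We use two kinds of discrete valuations of $L$: the order $\ord_q$ along an irreducible polynomial $q\in k[\eps,p]$, and the order of vanishing along a linear subspace of codimension two. In each case $\cO$ denotes the valuation ring, $\F$ the residue field, and $\hat\cO\subset\hat L$ the completions. The \emph{residue} of a unit is its class in $\F$.

A geometric derivation is \emph{logarithmic} if it preserves $\cO$ and its maximal ideal. These derivations form a free $\cO$-module, and the elements of the dual module are the \emph{logarithmic forms}. The form $dG/G$ is logarithmic for every $G\neq0$. For $\ord_q$, a function, derivation or form is \emph{regular} if its coefficients in the coordinates $(x,\eps,p)$ lie in $\cO$.

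The next statement is a version of Ziglin's lemma \cite{Ziglin}.

\begin{Lemma}\label{le:ziglin}
Let $\C\subset C'\subset K'$ be subfields of $\hat L$ with $C'\subset\hat\cO$, and let $r=\operatorname{rank}K'-\operatorname{rank}C'\geq1$. Then $K'$ contains $r-1$ units whose residues are algebraically independent over the residues of $C'$.
\end{Lemma}

\begin{proof}
Let $\Theta$ be the wedge product of a basis of the span of $dC'$. Choose $G_1,\dots,G_r\in K'$ so that
\[
\Theta\wedge \frac{dG_1}{G_1}\wedge\dots\wedge\frac{dG_r}{G_r}
\]
is nonzero and has the least possible order, measured in the module of logarithmic forms. This is possible because the orders are bounded below by that of $\Theta$. After a monomial substitution we may assume that $G_2,\dots,G_r$ are units.

Suppose that their residues satisfy a polynomial relation $Q$ over $C'$, and take $Q$ of least degree. Some partial derivative of $Q$, say the one with respect to $G_2$, is a unit at $(G_2,\dots,G_r)$. Then $Q(G_2,\dots,G_r)\neq0$, since the form above is nonzero. Replacing $G_2$ by $Q(G_2,\dots,G_r)$ lowers the order of the form, a contradiction.
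\end{proof}

\section{Fundamental algebraic system}\label{se:system}

Let $\dd:k\to\Omega$ be the universal $\C$-linear derivation, so that $\Omega$ is the $k$-vector space of K\"ahler differentials. Every $\C$-linear derivation $\delta$ of $k$ is the composition of $\dd$ with a unique linear form on $\Omega$. Applying this form to an $\Omega$-valued object is called \emph{specializing to $\delta$}. The formula
\[
\partial_i(a\,\dd b)=(\partial_ia)\,\dd b+a\,\dd(\partial_ib)
\]
defines a flat connection on $\Omega$. We extend $\dd$ and all $\delta$ to $L$ by letting them kill $\eps$ and $p$. Then $\dd$ commutes with $\partial_i$ and $\partial_{p_i}$.

Let $\cE$ be the space of geometric derivations killing $H$ and $\eps$. It is closed under brackets and has the basis $X_{F_1},\dots,X_{F_{2n-1}}$. The \emph{fundamental algebraic system}, named after its counterpart in \cite{JMZ}, is the linear system
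\begin{equation}\label{eq:fund}
\eta(X_F)=\dd F\qquad\text{for all }F\in K,
\end{equation}
whose unknown is a linear map $\eta:\cE\to\Omega\otimes_kL$.

\begin{Prop}\label{pr:closed}
System \eqref{eq:fund} has a unique solution, and this solution is a closed $1$-form on $\cE$. If $Z\in\cE$ is homogeneous of degree $0$, then $\eta(Z)$ is homogeneous of degree $1$.
\end{Prop}

\begin{proof}
The equations for the $F_a$ determine $\eta$ and give the homogeneity. The other equations follow from Corollary~\ref{co:K} and the chain rule. For $F,G\in K$,
\[
d\eta(X_F,X_G)=\{F,\dd G\}-\{G,\dd F\}-\dd\{F,G\}=0.\qedhere
\]
\end{proof}

Denote by $\eta_\delta$ the specialization of $\eta$ to $\delta$. Extend $\eta_\delta$ linearly to all geometric derivations killing $\eps$, and set
\[
Y_\delta G=\eta_\delta(X_G),\qquad D_\delta=\delta-Y_\delta .
\]
Then $Y_\delta$ is a geometric derivation killing $\eps$. Changing the extension adds a multiple of $X$ to it. By \eqref{eq:fund},
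\begin{equation}\label{eq:D}
D_\delta K=0 .
\end{equation}
Thus $Y_\delta$ is the infinitesimal map which matches the integrals with their deformation by $\delta$.

\begin{Def}
An irreducible $q\in k[\eps,p]$ is a \emph{pole} of $\eta_\delta$ if $\eta_\delta(Z)$ is not regular along $q$ for some regular $Z\in\cE$. It is a pole of $\eta$ if it is a pole of some $\eta_\delta$.
\end{Def}

Since $p\neq0$ modulo $q$, the polynomial $q$ is not a pole of $\eta_\delta$ exactly when $Y_\delta$ can be chosen regular along $q$. The set of poles of $\eta$ is stable under conjugation. Sections \ref{se:div}--\ref{se:nopoles} prove the following result.

\begin{Theorem}\label{th:nopoles}
The form $\eta$ has no poles.
\end{Theorem}

Let us first draw the consequence that we need.

\begin{Coro}\label{co:lie}
There is a vector $v\in\Omega^n$ such that, for all $F\in K$,
\[
\dd F=\sum_iv^i\partial_iF-\sum_{i,l}(\partial_iv^l)\,p_l\,\partial_{p_i}F .
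\]
In other words, $\dd$ acts on the integrals as the Lie derivative along $v$.
\end{Coro}

\begin{proof}
The rotations $\rho^{il}=p^i\partial_{p_l}-p^l\partial_{p_i}$ span the vertical part of $\cE$. By Theorem~\ref{th:nopoles} and homogeneity, the $\eta(\rho^{il})$ are linear forms in $p$. They are the components of a bivector whose wedge product with $p^\sharp$ vanishes. By exactness of the Koszul complex, there is $v\in\Omega^n$ such that $\eta'=\eta+d(v\cdot p)$ vanishes on all the $\rho^{il}$.

Hence $\eta'=\sum b_i\,dx^i$ on $\cE$. As $\eta'$ is closed, the $b_i$ are killed by the rotations, so they are functions of $|p|^2$ and $\eps$. Therefore $\sum b_ip^i$ is odd in $p$. It is also even, being equal to $\dd H+X(v\cdot p)$. So it vanishes, and applying the rotations gives $b_i=0$. Finally $\dd F=\eta(X_F)=\{v\cdot p,F\}$.
\end{proof}

\section{Divisibility and consequences}\label{se:div}

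If $q$ does not divide $j$, then by \eqref{eq:j} the $X_{F_a}$ form a basis of the regular part of $\cE$, and $q$ is not a pole. So every pole $q$ divides $j$. In particular it is homogeneous, and $Xj=0$ implies that
\begin{equation}\label{eq:div}
q\ \text{ divides }\ Xq .
\end{equation}
Thus $X$ acts on the residue field $\F$, which is the function field of $S=\{q=0\}$.

\begin{Lemma}\label{le:crit}
Let $q$ divide $j$. Suppose that $\hat\cO$ contains units $G_2,\dots,G_{2n}$ which are killed by $X$ and $D_\delta$, and whose residues have rank $2n-1$. Then $q$ is not a pole of $\eta_\delta$.
\end{Lemma}

\begin{proof}
Choose a regular geometric derivation $Y_1$ with $Y_1q=\delta q$ (for $q=\eps$ take $Y_1=0$). Then $(\delta-Y_1)j/j$ and the $(\delta-Y_1)G_i$ lie in $\hat\cO$. The logarithmic forms $dj/j,dG_2,\dots,dG_{2n}$ are independent modulo $q$. Hence some logarithmic derivation $Y_2$, with coefficients in $\hat\cO$, agrees with $\delta-Y_1$ on $j$ and on the $G_i$. The difference $Y_\delta-Y_1-Y_2$ kills these $2n$ independent integrals, so it is a multiple of $X$.
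\end{proof}

For a space $W$ of covectors, let $k_W=\{a\in k: da\in W\}$. When $W$ is spanned by $dz$ we write $k_z$.

\begin{Prop}\label{pr:pole}
Let $q$ be a pole of $\eta$.
\begin{enumerate}
\item[(i)] Up to a factor in $k$, we have $q=P:=Xz=dz(p^\sharp)$ for a nonconstant $z\in k$. There is a covector $\alpha$ such that
\[
g(dz,dz)=0,\qquad g(dz,dV)=0,\qquad \Hess z(u,u)=\alpha(u)\,dz(u).
\]
In particular $XP=\alpha P$, where $\alpha$ stands for $\alpha(p^\sharp)$.
\item[(ii)] If $\delta$ vanishes on $k_z$, then $P$ is not a pole of $\eta_\delta$.
\item[(iii)] Let $n\geq3$ and let $m\geq1$ be the order of the pole. Along $S$ we have $P^m\eta=A\,dP$ on $\cE$, with $0\neq A\in\Omega\otimes\F$. Moreover $X_P$ kills the residues of all units of $K$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma~\ref{le:ziglin}, there are units $G_2,\dots,G_{2n}\in K$ whose residues are algebraically independent over $\C$. By Lemma~\ref{le:crit} these residues have rank less than $2n-1$. Proposition~\ref{pr:zero} then shows that $\cC(\{X\})\neq k^n$.

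So some nonzero covector $\theta$ vanishes on $p^\sharp$ along $S$. Hence $q$ is proportional to $\theta(p^\sharp)$, and $\cC(\{X\})=\ker\theta$. The space $\cL=\cL(\{X\})$ has dimension $2n-1$ and contains $X$, so the residues have rank at most $2n-2$ along $\cL$. By Proposition~\ref{pr:zero} they are algebraically dependent over the kernel $C'\subset k$ of $\ker\theta$. Thus $C'$ contains a nonconstant $z$. We may take $\theta=dz$, and then $C'=k_z$. Since $XP=\Hess z(p^\sharp,p^\sharp)-\eps\, g(dz,dV)$, property \eqref{eq:div} gives all of (i) except the equality $g(dz,dz)=0$.

\emph{Proof of} (ii). For $a\in k_z$ write $da=a'dz$; then $a'\in k_z$. Choose a nonzero polynomial $Q$ over $k_z$ vanishing at the residues of $G=(G_2,\dots,G_{2n})$, with as few monomials as possible and with one coefficient equal to $1$. Let $Q'$ be obtained by differentiating its coefficients. It is nonzero, because the residues are independent over $\C$, and it has fewer monomials than $Q$. Hence $Q'(G)$ is a unit.

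For $\zeta\in z+q\hat\cO$ and $a\in k_z$, set
\[
a\langle\zeta\rangle=\sum_{i\geq0}a^{(i)}\,\frac{(\zeta-z)^i}{i!}.
\]
This embeds $k_z$ into $\hat\cO$, and $a\langle\zeta\rangle$ has residue $a$. If $\Delta$ is a geometric derivation or $\Delta=D_\delta$, then $\Delta a=a'\Delta z$ on $k_z$, and therefore
\begin{equation}\label{eq:chain}
\Delta\, a\langle\zeta\rangle=a'\langle\zeta\rangle\,\Delta\zeta .
\end{equation}
By Hensel's lemma we can choose $\zeta$ with $Q\langle\zeta\rangle(G)=0$. Applying $X$ and $D_\delta$ to this equation gives $X\zeta=D_\delta\zeta=0$. By \eqref{eq:D} and \eqref{eq:chain}, both derivations kill the field $K'$ generated by $K$ and $k_z\langle\zeta\rangle$.

The field $K'$ has rank $2n$, and $k_z\langle\zeta\rangle$ has rank $1$. Lemma~\ref{le:ziglin} yields $2n-2$ units of $K'$ whose residues are algebraically independent over $k_z$. By Proposition~\ref{pr:zero}, the differentials of these residues are independent on $\cL$. The form $dz$ is nonzero and vanishes on $\cL$. So these units and $\zeta$ satisfy the hypothesis of Lemma~\ref{le:crit}, which proves (ii).

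\emph{Proof of} (iii) \emph{and end of} (i). Assume that $n\geq3$ or that $g(dz,dz)\neq0$. Along $S$ the projections $\operatorname{grad}z$ and $p^\sharp$ of $X_P$ and $X$ are independent. Hence the restriction of $dP$ to $\cE$ is nonzero along $S$. The term of order $-m-1$ in $d\eta=0$ says that $dP\wedge P^m\eta$ vanishes along $S$. So $P^m\eta=A\,dP$ there.

For a suitable $\delta$, it follows that $P^mY_\delta$ reduces along $S$ to a nonzero multiple of $X_P$, modulo $X$. If $F\in K$ is a unit, then $Y_\delta F=\delta F$ is regular. Hence $X_P$ kills the residue of $F$.

If $g(dz,dz)\neq0$, then $\cC(\{X,X_P\})=k^n$. Proposition~\ref{pr:zero} would give rank $2n-1$ for the residues of the $G_i$, which is false.
\end{proof}

From now on a pole is always written $P=Xz$ as in Proposition~\ref{pr:pole}. Its conjugate $\bar P=X\bar z$ is a different pole, by \eqref{eq:pos}.

\begin{Lemma}\label{le:split}
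Let $P_1,P_2$ be nonproportional poles. Every derivation $\delta$ is a sum $\delta_1+\delta_2$ such that $P_2$ is not a pole of $\eta_{\delta_1}$ and $P_1$ is not a pole of $\eta_{\delta_2}$.
\end{Lemma}

\begin{proof}
Choose a vector $w$ with $dz_1(w)=0$ and $dz_2(w)=1$. As a derivation, $w$ kills $k_{z_1}$ and preserves $k_{z_2}$, where its kernel is $\C$. By the Wronskian criterion, $k_{z_1}$ and $k_{z_2}$ are linearly disjoint over $\C$. So there is a derivation $\delta_1$ of $k$ which equals $\delta$ on $k_{z_1}$ and vanishes on $k_{z_2}$. Apply Proposition~\ref{pr:pole}(ii) to $\delta_1$ and to $\delta_2=\delta-\delta_1$.
\end{proof}

We finish with some formulas attached to a pole $P$. Set
\[
\xi=\operatorname{grad}z,\qquad \lambda=g(dz,d\bar z)>0,\qquad N=\ker dz\cap\ker d\bar z,\qquad \beta=\alpha/2,
\]
so that
\begin{equation}\label{eq:hess}
\nabla dz=\beta\otimes dz+dz\otimes\beta .
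\end{equation}
Differentiating $g(dz,dz)=0$ and $g(dz,d\bar z)=\lambda$, we find
\[
\alpha(\xi)=0,\qquad \alpha(\bar\xi)=d\log\lambda(\bar\xi),\qquad \beta+\bar\beta=d\log\lambda\ \text{ on }N .
\]
Moreover $g([\xi,\bar\xi],w)=\lambda(\bar\beta-\beta)(w)$ for $w\in N$. We call $P$ \emph{untwisted} if $[\xi,\bar\xi]$ lies in the span of $\xi$ and $\bar\xi$. In that case
\begin{equation}\label{eq:alpha}
\alpha=d\log\lambda-\bar c\,d\bar z,\qquad \bar\alpha=d\log\lambda-c\,dz,\qquad\text{where } c=\lambda^{-1}d\log\lambda(\bar\xi).
\end{equation}

\section{Pairs and triples of null foliations}\label{se:pairs}

\subsection{Two-dimensional quotients}
Let $P_1=Xz_1$ and $P_2=Xz_2$ be nonproportional poles. Let $W$ be the span of $dz_1$ and $dz_2$, and let $W^\perp$ be the space of vectors annihilated by $W$. Set $s=P_2/P_1$ and $K_W=K\cap k_W(s)$.

\begin{Lemma}\label{le:quotient}
If $\alpha_2-\alpha_1=c_1dz_1+c_2dz_2$ with $c_1,c_2\in k_W$, then $K_W$ has rank $2$.
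\end{Lemma}

\begin{proof}
We have $Xs=P_1s(c_1+c_2s)$, so the field $k_W(s)$, of rank $3$, is stable under $X/P_1$. Let $\cL$ be the space of geometric derivations whose restriction to $k_W(s)$ is a multiple of $X$. It is closed under brackets, has dimension $2n-1$, and its kernel is $K_W$.

The vertical derivations killing $s$ form an $n$-dimensional subspace of $\cL$. Their brackets with $X$ project onto the hyperplane $dz_2=s\,dz_1$. So these derivations and $X$ generate $\cL$. Taking $s$ as one of the variables $\pi_i$, we can apply Proposition~\ref{pr:zero}.

The rank of $K$ along $\cL$ is $2n-2$. Hence $K$ has transcendence degree at most $2n-2$ over $K_W$. By Corollary~\ref{co:K}, the rank of $K_W$ is at least $2$. It cannot be $3$, since $Xz_1\neq0$.
\end{proof}

\subsection{Triples}

\begin{Prop}\label{pr:triple}
Three pairwise nonproportional poles are linearly independent.
\end{Prop}

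\begin{proof}
Suppose that $dz_3=a_1dz_1+a_2dz_2$ with $a_1a_2\neq0$. The plane $W$ contains three null lines, so it is isotropic. Let $U$ be the span of the vectors $\xi_i=\operatorname{grad}z_i$. By \eqref{eq:pos}, the pairing of $U$ with $\bar U$ is nondegenerate. Hence $dz_1,dz_2$ are coordinates on $\bar U$, and $W^\perp=U\oplus(U+\bar U)^\perp$.

Since $dz_3$ is closed, $a_1,a_2\in k_W$. Comparing Hessians modulo $\mathrm{Sym}^2W$ then gives $\alpha_1\equiv\alpha_3\equiv\alpha_2$ modulo $W$. Write $\alpha_2-\alpha_1=c_1dz_1+c_2dz_2$. We first prove that $c_1,c_2\in k_W$.

Let $R$ be the curvature tensor and set $T_i=\nabla\beta_i-\beta_i\otimes\beta_i$. For $w\in\ker dz_i$, the Ricci identity applied to \eqref{eq:hess} reads
\begin{equation}\label{eq:ricci}
-dz_i\bigl(R(w,u)u'\bigr)=d\beta_i(w,u)\,dz_i(u')+dz_i(u)\,T_i(w,u').
\end{equation}
For $w\in W^\perp$ we have $\nabla_wdz_i=\beta_1(w)\,dz_i$, and therefore
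\begin{equation}\label{eq:T}
(T_2-T_1)(w,u)=d(\beta_2-\beta_1)(w,u)=\tfrac12\sum_{i=1}^2 w(c_i)\,dz_i(u).
\end{equation}
For $u\in\bar U$, the vector $\xi_u=dz_2(u)\xi_1-dz_1(u)\xi_2$ lies in $U$ and is orthogonal to $u$. Formulas \eqref{eq:ricci} and \eqref{eq:T} give
\begin{equation}\label{eq:curv}
g\bigl(R(w,u)u,\xi_u\bigr)=dz_1(u)\,dz_2(u)\sum_{i=1}^2 w(c_i)\,dz_i(u).
\end{equation}
We show that the left-hand side vanishes for all $w\in W^\perp$.

\emph{Let $w\in(U+\bar U)^\perp$.} The left-hand side equals $g(R(u,\xi_u)w,u)$. Both $u$ and $w$ are annihilated by $\bar W$. The conjugate of \eqref{eq:T} gives $\bar T_1(u,w)=\bar T_2(u,w)$. The conjugate of \eqref{eq:ricci} then gives
\[
\theta\bigl(R(u,\xi_u)w\bigr)=-\bar T_1(u,w)\,\theta(\xi_u)\qquad\text{for all }\theta\in\bar W .
\]
For $\theta=g(u,\cdot)$ this is zero.

\emph{Let $w\in U$.} The expression $B(w,w';u)=g(R(w,u)u,w')$ is symmetric in $w,w'\in U$ and quadratic in $u\in\bar U$. For $i=1,2,3$, let $u_i$ span $\bar U\cap\ker dz_i$. By \eqref{eq:ricci}, $B(w,\xi_i;u_i)=0$ for all $w\in U$. Hence
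\[
B(w,w';u_i)=\kappa_i\,g(w,u_i)\,g(w',u_i)\qquad\text{for some }\kappa_i\in k .
\]
As $R$ is real, $B(\bar u_l,\bar u_l;u_i)$ is the conjugate of $B(\bar u_i,\bar u_i;u_l)$. So $\kappa_i=\bar\kappa_l$ whenever $g(u_i,\bar u_l)\neq0$, and in particular the $\kappa_i$ are real. Among three distinct lines of a Hermitian plane, at most one pair is orthogonal. Thus all the $\kappa_i$ have a common value $\kappa$.

A quadratic form on a plane is determined by its restrictions to three lines. Therefore $B(w,w';u)=\kappa\, g(w,u)g(w',u)$ for all $u\in\bar U$, and $B(w,\xi_u;u)=0$.

By \eqref{eq:curv} we obtain $c_1,c_2\in k_W$. Lemma~\ref{le:quotient} provides independent $\psi_1,\psi_2\in K_W$. Their differentials span the annihilator of $X$ in the span of $dz_1,dz_2,ds$. So $dz_2-s\,dz_1$ is a combination of $d\psi_1$ and $d\psi_2$ with coefficients in $k(s)$.

Now consider the pole $\bar P_1$; note that $n\geq4$ here. The forms $P_1,P_2,\bar P_1$ are independent, so $s$ remains transcendental over $k$ along $\bar P_1=0$. All nonzero elements of $k(s)$ are therefore units there. By Proposition~\ref{pr:pole}(iii), $X_{\bar P_1}$ kills the residues of $\psi_1$ and $\psi_2$. Hence $dz_2(\bar\xi_1)=s\,dz_1(\bar\xi_1)$. Since $dz_1(\bar\xi_1)\neq0$, this gives $s\in k$, a contradiction.
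\end{proof}

\subsection{Conjugate pairs}
Let $P$ be a pole, let $W$ be the span of $dz$ and $d\bar z$, and set $\tau=P/\bar P$.

\begin{Lemma}\label{le:surface}
Suppose that $P$ is untwisted and that the function $c$ in \eqref{eq:alpha} lies in $k_W$. Then $K_W$ contains an element $t$ with $\ord_Pt\neq0$, and a unit $G$ whose residue is a nonconstant element of $k_z$.
\end{Lemma}

\begin{proof}
By \eqref{eq:alpha}, Lemma~\ref{le:quotient} applies with $s=\tau$. Let $\psi_1,\psi_2\in K_W$ be independent. Lemma~\ref{le:ziglin} gives a unit $G\in K_W$ with nonconstant residue. This residue lies in $k$ and is killed by $X$ along $S$, so it lies in $k_z$.

The form $\omega=c\,dz+\bar c\,d\bar z$ is closed. Indeed, $d\omega$ is a multiple of $dz\wedge d\bar z$. Moreover $d\omega(\xi,\bar\xi)=0$, because $d\log\lambda-\omega$ vanishes on $\xi$, $\bar\xi$ and $[\xi,\bar\xi]$.

We have $\{\tau,z\}=-\lambda\tau/\bar P$ and $\{\tau,\bar z\}=\lambda/\bar P$. The form $d\psi_1\wedge d\psi_2$ is a nonzero multiple of $\iota_X(dz\wedge d\bar z\wedge d\tau)$, and $Xz=\tau X\bar z$. It follows that
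\[
J:=\{\psi_1,\psi_2\}=\lambda r/\bar P\qquad\text{with }0\neq r\in k_W(\tau).
\]
Put $f=\tau r^2=J^2P\bar P/\lambda^2$. Since $XJ=0$, formula \eqref{eq:alpha} gives $Xf/f=-\omega(X)$. So the closed form $\varpi=df/f+\omega$ vanishes on $X$ and is invariant under $X$. Consequently
\[
\varpi=b_1d\psi_1+b_2d\psi_2\qquad\text{with }b_1,b_2\in K_W .
\]
If $\ord_P$ were trivial on $K_W$, then $\varpi$ would be regular along $P$. This is impossible, because $\ord_Pf$ is odd.
\end{proof}

\section{Weighted approximation and absence of poles}\label{se:nopoles}

In the first two subsections $n\geq3$ and $P$ is a pole of order $m$, with leading coefficient $A$ as in Proposition~\ref{pr:pole}(iii).

\subsection{Approximation along the real leaves}
Take an orthonormal basis of $N$ over $k_0$, and let $u=(u_1,\dots,u_{n-2})$ be the corresponding momenta. Then
\[
H=P\bar P/\lambda+\tfrac12|u|^2+\eps V .
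\]
Use $H$ as a coordinate in place of $u_1$. The coordinate derivations at fixed $H$ and $\eps$ form a commuting basis of $\cE$. We denote them by $\partial_P$, $\partial_{\bar P}$, and $Z_a$ for the coordinates $x^i,u_2,\dots,u_{n-2}$. Extend $\eta$ by $\eta(\partial_H)=0$.

We call \emph{weight} the order of vanishing along $P=\bar P=0$. The leading part of a function is a homogeneous rational function of $(P,\bar P)$ over $k(u,\eps)$. A derivation has weight at least $w$ if it raises all weights by at least $w$. It then induces a derivation of degree $w$ on leading parts. Thus $\partial_P$ and $\partial_{\bar P}$ have weight $-1$ and induce the usual partial derivatives, while $X$ and the $Z_a$ have weight at least $0$.

The only null lines in the span of $dz$ and $d\bar z$ are those of $dz$ and $d\bar z$. So $P$ and $\bar P$ are the only poles that vanish on the subspace $P=\bar P=0$.

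\begin{Lemma}\label{le:weight}
The coefficient $A$ vanishes to order at least $m$ along $\bar P=0$. If $P$ is not untwisted, it vanishes to order at least $m+1$.
\end{Lemma}

\begin{proof}
Let $\nu$ be the least weight of $\eta_\delta(\partial_P)$ and $\eta_\delta(\partial_{\bar P})$, over all $\delta$. Let $a_\delta$ and $b_\delta$ be the parts of weight $\nu$ of these two functions. They are Laurent polynomials in $P,\bar P$ over $k(u,\eps)$. Since $\eta$ is closed, so is the form
\[
\vartheta_\delta=a_\delta\,dP+b_\delta\,d\bar P
\]
on the $(P,\bar P)$-plane.

Closedness also gives $\partial_P\eta(Z_a)=Z_a\eta(\partial_P)$, and the same with $\bar P$. By Euler's identity, $\eta(Z_a)$ has weight at least $\min(\nu+1,0)$. If $\nu=0$, its part of weight $0$ does not depend on $P,\bar P$.

From $Y_\delta G=\eta_\delta(X_G)$ we get
\begin{equation}\label{eq:Yz}
Y_\delta z=-\lambda\,\eta_\delta(\partial_{\bar P}),\qquad Y_\delta\bar z=-\lambda\,\eta_\delta(\partial_P).
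\end{equation}
Modulo combinations of the $\eta_\delta(Z_a)$ with polynomial coefficients, we also get
\[
Y_\delta P\equiv\{P,\bar P\}\,\eta_\delta(\partial_{\bar P}),\qquad Y_\delta\bar P\equiv-\{P,\bar P\}\,\eta_\delta(\partial_P).
\]
The functions $Y_\delta x^i$ and $Y_\delta u_a$ have weight at least $\min(\nu,0)$. The bracket $\{P,\bar P\}$ is the momentum of $[\xi,\bar\xi]$. Its part $\varphi$ of weight $0$ vanishes exactly when $P$ is untwisted.

We claim that in each of the two cases below there is a homogeneous function $\ell(P,\bar P)$, of positive degree and independent of $\delta$, such that
\begin{equation}\label{eq:ell}
\vartheta_\delta\wedge d\ell=0\qquad\text{for all }\delta .
\end{equation}

\emph{Case 1: $\varphi=0$ and $\nu<0$.} Then $D_\delta$ has weight at least $\nu$. The residue field of the weight is $\F=k(u,\eps,\tau)$. By Lemma~\ref{le:ziglin}, choose $2n-1$ units of $K$ with algebraically independent residues. Let $\cN\subset\cT$ be the common kernel of the differentials of these residues. It contains the derivation induced by $X$.

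If $\cC(\cN)$ were $k^n$, Proposition~\ref{pr:zero} would show that $\cN$ is spanned by $X$, since $\dim\cT=2n$. We would then have $\cC(\cN)=N$, which is absurd. So $\cC(\cN)$ is a proper subspace containing $N$, and $(dz,d\bar z)$ maps it into a line of $k^2$.

The derivation $P^{-\nu}D_\delta$ induces an element of $\cT$, which lies in $\cN$ by \eqref{eq:D}. By \eqref{eq:Yz}, the vector $(b_\delta,a_\delta)$ therefore belongs to a fixed line defined over $k$. This is \eqref{eq:ell}, with $\ell$ linear.

\emph{Case 2: $\varphi\neq0$ and $\nu\leq0$.} Then $D_\delta$ has weight at least $\nu-1$. The induced derivation of degree $\nu-1$ is
\[
-\varphi\,(b_\delta\,\partial_P-a_\delta\,\partial_{\bar P}),
\]
plus a constant vector field on the plane if $\nu=0$. In the latter case we absorb this field by adding a constant form to $\vartheta_\delta$, which does not affect its poles. By \eqref{eq:D}, the induced derivation kills the leading part $\ell$ of $j$. The degree of $\ell$ is positive because $P$ divides $j$. This is \eqref{eq:ell}.

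In both cases, the ratio $r$ of two nonzero forms $\vartheta_\delta$ has degree $0$ and satisfies $dr\wedge d\ell=0$. Contracting with the Euler field gives $dr=0$. So all nonzero $\vartheta_\delta$ have the same poles in the plane.

Suppose that some $\vartheta_\delta$ has a pole along $P=0$. By Lemma~\ref{le:split}, some $\vartheta_{\delta_1}$ has a pole along $P=0$ and none along $\bar P=0$. The conjugate derivation gives a form with a pole along $\bar P=0$, a contradiction. By symmetry, all the $\vartheta_\delta$ are polynomial.

We conclude that $\nu\geq0$ in all cases. Moreover, if $\varphi\neq0$, the part of weight $0$ of $\eta(\partial_P)$ does not contain the monomial $\bar P^m/P^m$. Since $A$ is the restriction of $P^m\eta(\partial_P)$ to $S$, the lemma follows.
\end{proof}

\subsection{The leading coefficient}
The field $\rho=P\partial_P-\bar P\partial_{\bar P}$ belongs to $\cE$. It fixes $x$ and $u$, so it is linear in the momenta.

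\begin{Lemma}\label{le:lead}
We have $m\geq2$ and $A=a\bar P^m$ with $0\neq a\in\Omega$. The pole $P$ is untwisted, and $\eta(\rho)$ has a pole of order exactly $m-1$ along $S$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{pr:pole}(iii), $\eta(\partial_{\bar P})$ has a pole of order at most $m-1$. Let $A_1$ be the restriction of $P^{m-1}\eta(\partial_{\bar P})$ to $S$. The relation $\partial_P\eta(\partial_{\bar P})=\partial_{\bar P}\eta(\partial_P)$ gives $(1-m)A_1=\partial_{\bar P}A$. By Lemma~\ref{le:weight}, $\partial_{\bar P}A\neq0$, so $m\geq2$.

The restriction of $P^{m-1}\eta(\rho)$ to $S$ is $B=A-\bar PA_1$. Hence
\begin{equation}\label{eq:B}
(m-1)B=(m-1+\bar P\partial_{\bar P})A .
\end{equation}
In particular $B$ is nonzero and vanishes to order at least $m$ along $\bar P=0$.

We claim that $B$ is a polynomial. It can be singular only along the intersection of $S$ with the zero set of another pole $P_2$. By Proposition~\ref{pr:triple}, no third pole vanishes on this intersection. Split $\delta=\delta_1+\delta_2$ by Lemma~\ref{le:split}, with $P_1=P$. Since $m\geq2$, the form $\eta_{\delta_2}$ does not contribute to $B$. The function $P^{m-1}\eta_{\delta_1}(\rho)$ is regular at the generic point of the intersection. This proves the claim.

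By Proposition~\ref{pr:closed}, $B$ is homogeneous of degree $m$. So it is $\bar P^m$ times an element of $\Omega$. The operator in \eqref{eq:B} is injective on power series in $\bar P$, so the same holds for $A$. By Lemma~\ref{le:weight}, $P$ is untwisted.
\end{proof}

\subsection{Proof of Theorem~\ref{th:nopoles}}
Suppose that $P$ is a pole, and let first $n\geq3$. We have
\[
X\eta(\partial_P)-\partial_P\,\eta(X)-\eta([X,\partial_P])=0 .
\]
Here $\eta(X)=\dd H$ is a polynomial, and $[X,\partial_P]P=-\alpha$ along $S$. The term of order $-m$ therefore gives $XA=(m-1)\alpha A$ along $S$. By Lemma~\ref{le:lead}, this means that
\[
\nabla_wa=\bigl((m-1)\alpha-m\bar\alpha\bigr)(w)\,a\qquad\text{for all }w\in\ker dz,
\]
where $\nabla$ denotes the connection on $\Omega$. This connection is flat and $a\neq0$. So $(m-1)d\alpha-m\,d\bar\alpha$ vanishes on $\ker dz$. By \eqref{eq:alpha}, $d\bar c\wedge d\bar z$ vanishes on $\ker dz$. Hence $d\bar c$ vanishes on $N$, that is, $c\in k_W$.

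Let $t$ and $G$ be given by Lemma~\ref{le:surface}. Consider the logarithmic forms along $S$ which lie in the span of $dz,d\bar z,d\tau$ and vanish on $X$. The forms $dG$ and $dt/t$ are independent modulo $P$, so they form a basis of this $\cO$-module. Hence
\[
dz-\tau\,d\bar z=b_1\,dG+b_2\,dt/t,\qquad b_1,b_2\in\cO .
\]
Since the left-hand side and $dG$ are regular, $b_2\in P\cO$. Evaluating on $Y_\delta$ and using \eqref{eq:D} and \eqref{eq:Yz}, we obtain
\[
\lambda\,\eta_\delta(\rho)/\bar P=b_1\,\delta G+b_2\,\delta t/t .
\]
The right-hand side is regular along $S$ for every $\delta$. This contradicts Lemma~\ref{le:lead}.

Let now $n=2$. Then $N=0$ and $k_W=k$, so Lemma~\ref{le:surface} applies directly. Moreover $dV$ is orthogonal to $dz$ and $d\bar z$, so $dV=0$ and $P\bar P/\lambda\in K$. Set $e=\ord_Pt$. The residue of the unit $t^{-1}(P\bar P/\lambda)^e$ is $\bar P^{2e}$ times a nonzero element of $k$. Together with the residues of $G$ and $\eps$, it gives rank $3$. This contradicts Lemma~\ref{le:crit}. \qed

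\section{From Taylor series to smooth functions}\label{se:smooth}

We use the following fact, proved in Appendix~\ref{ap:nash}.

\begin{Prop}\label{pr:nash}
Let $b$ be a $C^\infty$ function on an open subset of $\R^d$ whose Taylor series at every point is algebraic over $\R(y_1,\dots,y_d)$. Then $b$ is Nash near every point.
\end{Prop}

Let $\mathcal F$ be the bundle of linear frames of $M$. It has dimension $n'=n+n^2$ and local coordinates $(x,e)$, where $e=(e_a^i)$. The standard horizontal fields of the Levi-Civita connection and the fundamental vertical fields form a parallelism $E_1,\dots,E_{n'}$ of $\mathcal F$.

The homogeneous parts of the polynomial integrals are symmetric tensors, and they include $g^{-1}$ and $V$. Let $\mathcal B\subset C^\infty(\mathcal F)$ be the algebra generated by the frame components of these tensors and of all their covariant derivatives. It is stable under the $E_a$.

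\begin{Lemma}\label{le:trdeg}
At every point of $\mathcal F$, the Taylor series of any $n'+1$ elements of $\mathcal B$ are algebraically dependent.
\end{Lemma}

\begin{proof}
Expanding in $x$ maps $\mathcal B$ to $k(e)$. By Corollary~\ref{co:lie}, $\dd$ acts on the tensors above as the Lie derivative along $v$. Since $\dd$ commutes with the $\partial_i$ and the Levi-Civita connection is natural, the same holds for their covariant derivatives. Therefore the K\"ahler differential of $b\in\mathcal B$ in $k(e)$ is
\[
\sum_iv^i\,\partial_ib+\sum_{a,l}\Bigl(\dd e^l_a+\sum_ie^i_a\,\partial_iv^l\Bigr)\frac{\partial b}{\partial e^l_a}.
\]
These differentials lie in a space of dimension at most $n'$. In characteristic zero this bounds the transcendence degree by $n'$.
\end{proof}

\begin{Lemma}\label{le:imm}
The differentials of the elements of $\mathcal B$ span every cotangent space of $\mathcal F$.
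\end{Lemma}

\begin{proof}
We use the classical device of extending a vector by the flows of the parallelism, as in \cite{Nomizu}. Suppose that a nonzero vector $\zeta$ at $e_0\in\mathcal F$ kills $\mathcal B$. For small $c\in\R^{n'}$, let $\phi_c$ be the time-one flow of $E_c=\sum c_aE_a$. Define a vector field $\tilde\zeta$ near $e_0$ by $\tilde\zeta(\phi_c(e_0))=d\phi_c(\zeta)$.

For $b\in\mathcal B$, the Taylor series in $c$ of $(\tilde\zeta b)(\phi_c(e_0))$ is $\sum_r\zeta(E_c^rb)/r!=0$. So the Taylor series of $\tilde\zeta$ is a nonzero formal field which kills the components of all the $F_a$. Equivalently, there is a nonzero derivation
\[
\sum_i w^i\partial_i+\sum_{i,l} a^l_i\,p_l\,\partial_{p_i}
\]
which kills the $F_a$, with coefficients $w^i,a^l_i$ in a field of formal series and independent of $p$. By Lemma~\ref{le:j} it is a multiple $\mu X$. Then $w=\mu p^\sharp$, which forces $\mu=0$ because $n\geq2$. This is a contradiction.
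\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{le:imm}, we can choose coordinates $y_1,\dots,y_{n'}\in\mathcal B$ on a ball around a given point of $\mathcal F$. By Lemma~\ref{le:trdeg} and Proposition~\ref{pr:nash}, every element of $\mathcal B$ is a Nash function of $y$ on this ball. The fields $E_a$ are Nash as well, since $E_ay_i\in\mathcal B$.

In these coordinates, take an affine $n$-plane through the point which is transversal to the fiber. A small piece of it is a local section of $\mathcal F\to M$, and its affine coordinates give a chart of $M$. The frame defined by this section is the projection of the horizontal fields $E_a$ onto the plane along the vertical ones. It is Nash by Cramer's rule. The components of $g^{-1}$, $V$ and the polynomial integrals in this frame belong to $\mathcal B$. So their coefficients in the chart are Nash.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:euclid}]
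Let $x$ be Cartesian coordinates centered at any point of $M$, and let $\delta$ be a derivation of $k$ which vanishes on $\C(x)$. By Corollary~\ref{co:lie}, $\delta$ agrees on $K$ with a derivation $Y=\sum w^i\partial_i+\sum a^l_ip_l\partial_{p_i}$ whose coefficients lie in $k$.

Consider the residues of the units of $K$ along $\eps=0$. They are rational integrals of the free flow $X_0=\sum p_i\partial_i$. By Lemma~\ref{le:ziglin} and Proposition~\ref{pr:zero}, they have rank $2n-1$. By Proposition~\ref{pr:zero} again, they are algebraic over the field generated by the $p_i$ and the $x^ip_l-x^lp_i$. Hence $\delta$ kills them, and so does $Y$. Thus $Y$ is a multiple of $X_0$, which forces $Y=0$.

It follows that $\eps\,\delta V=\delta H=0$ for every such $\delta$. So the Taylor series of $V$ is algebraic over $\C(x)$, hence over $\R(x)$. By Proposition~\ref{pr:nash}, $V$ is locally Nash. Since $M$ is connected, $V$ is Nash.
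\end{proof}

\appendix

\section{Proof of Proposition~\ref{pr:zero} on functional independence}\label{ap:zero}

We bound the order of vanishing of a polynomial in the $G_i$ by propagating it along chains of flows. Arguments of this type are familiar from the study of Seshadri constants \cite{EKL,HK}.

Write $\F=k(\pi)(u)$, where $u$ is a simple root of a polynomial $q(\pi,u)$. The reduced echelon basis $Z_1,\dots,Z_r$ of $\cL$ is commutative, and we may arrange that it contains the chosen $\partial_{\pi_i}$. The Taylor map
\[
a\mapsto\hat a=\sum_\gamma(Z^\gamma a)\,y^\gamma/\gamma!
\]
is a ring homomorphism $\F\to\F[[y_1,\dots,y_r]]$ which turns $Z_i$ into $\partial_{y_i}$. It sends each $Z\in\cL$ to a formal vector field $\hat Z$.

Elements which are linearly independent over $C'$ have Taylor series linearly independent over $\F$. To see this, take a shortest relation $\sum_l c_lZ^\gamma a_l=0$, valid for all $\gamma$, with $c_1=1$. Applying $Z_i$ to it gives $Z_ic_l=0$.

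Suppose that the $dG_i$ have rank $\rho<m$ on $\cL$. Clearly $\rho\geq1$. By the formal constant rank theorem, all the $\hat G_i$ are power series in $\rho$ formal coordinates. The polynomials of degree at most $d$ in the $\hat G_i$, with coefficients in $\F$, form a space of dimension at least $d^m/m!$. Vanishing to order $s$ imposes at most $s^\rho$ conditions on them. So for large $d$ there is such a polynomial $f\neq0$ whose order at $0$ is at least $c\,d^{m/\rho}$, with $c>0$ independent of $d$. We will show that this order is $O(d)$, which is a contradiction.

Let $\Psi(t)$ be a formal map with values in $y$-space and with $\Psi(0)=0$. Say that $f$ has order at least $s$ along $\Psi$ if all its derivatives of order less than $s$ vanish on $\Psi$. Let $Z$ be an element of $\cN$ or a chosen $\partial_{\pi_i}$, and set $\Psi'(t,t')=e^{t'\hat Z}\Psi(t)$. We claim that
\begin{equation}\label{eq:step}
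\ord_{\Psi'}f\geq\frac{\ord_\Psi f-Cd}{C+1},
\end{equation}
where $C$ does not depend on $d$.

If $Z\in\cN$, then $f$ is invariant under the flow of $\hat Z$, and the order does not change.

Let $Z=\partial_{\pi_i}$. There is a polynomial $b\in k[\pi,u]$, nonzero in $\F$, which is a common denominator for the $G_l$ and for the action of the $Z_l$. By induction, a derivative $\partial^\gamma f$ has the form $f_\gamma/\hat b^{\,e}$. Here $f_\gamma$ is an $\F$-linear combination of Taylor series of elements of $k[\pi,u]$ of degree $O(d+|\gamma|)$.

Along $\Psi'$, the Taylor series of the elements of $k$ and of the $\pi_l$ with $l\neq i$ do not depend on $t'$, while $\hat\pi_i$ is translated by $t'$. So $(t',\hat u)$ describes a branch of a plane curve of degree at most $\deg q$ over the fraction field of $\F[[t]]$. By B\'ezout's theorem, $\partial^\gamma f\circ\Psi'$ either vanishes identically or has order at most $C(d+|\gamma|)$ in $t'$. On the other hand, its order in $t'$ is at least $\ord_\Psi f-|\gamma|$. This proves \eqref{eq:step}.

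Starting from the constant map $0$, choose a finite composition $\Psi$ of such flows whose Jacobian matrix has maximal rank. By maximality, every generator of $\cL$ is tangent to $\Psi$: along $\Psi$, it is a combination of the $\partial\Psi/\partial t_l$ over the fraction field of $\F[[t]]$. Tangency is preserved by brackets, so the rank is $r$.

Consequently $f\circ\Psi\neq0$. Otherwise all derivatives of $f$ would vanish on $\Psi$, and $f$ would be zero. So $\ord_\Psi f=0$. The number of flows in $\Psi$ does not depend on $d$. Iterating \eqref{eq:step} shows that the order of $f$ at $0$ is $O(d)$. \qed

\section{Proof of Proposition~\ref{pr:nash} on pointwise algebraic functions}\label{ap:nash}

An algebraic power series converges to a Nash function, and the restriction of a Nash function to a line is Nash \cite[Chapter~8]{BCR}. So it suffices to show that $b$ is analytic when $d=1$. Indeed, in general $b$ then agrees with the sum of its Taylor series at a point along every line through that point.

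Let $d=1$. We adapt the Baire category argument of \cite{CS} for pointwise polynomial functions, and start with an observation.

\smallskip
$(*)$ \emph{If $b$ satisfies a nonzero polynomial equation on one side of a point $y_0$, then on that side, near $y_0$, it equals the sum of its Taylor series at $y_0$.}
\smallskip

This holds because $b$ is there a branch of an algebraic function. It is therefore the sum of a Puiseux series, which must be its Taylor series.

Let $\Sigma$ be the closed set of points where $b$ is not analytic, and suppose that $\Sigma\neq\emptyset$. Let $\mathcal R_D(y)$ be the space of polynomials of degree at most $D$ which annihilate the Taylor series of $b$ at $y$. The sets $\{y:\mathcal R_D(y)\neq0\}$ are closed and cover $\Sigma$. By Baire's theorem, there are an integer $D$ and an open interval $I$ meeting $\Sigma$ such that $\mathcal R_D\neq0$ on $I\cap\Sigma$.

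On each component of $I\setminus\Sigma$ the function $b$ is Nash. By $(*)$, the space $\mathcal R_D$ is constant there and equal to its value at an endpoint in $I\cap\Sigma$. So the minimum of $\dim\mathcal R_D$ on $I$ is positive and is attained at some $y_0\in\Sigma$.

The space $\mathcal R_D(y)$ is the kernel of the infinite matrix formed by all derivatives of the monomials $y^ib^l$ with $i+l\leq D$. By semicontinuity its dimension is constant near $y_0$, so it is a smooth vector bundle there. Differentiating the equations of the kernel shows that the derivative of a section is again a section. Hence this bundle is constant.

Thus $b$ satisfies one polynomial equation in a neighborhood of $y_0$. By $(*)$ it is analytic at $y_0$, a contradiction. \qed

\end{document}
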